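\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sico}{\mathrm{sc}}
\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}

\title{Weak approximation in semisimple groups in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kneser asked whether simply connected groups have weak approximation over every field, and Platonov conjectured that adjoint groups do. Both statements hold over number fields and function fields of complex surfaces, and both fail in general. We prove that every simply connected group has weak approximation over the function field of a complex threefold, and over the function field of a curve over a number field at the places of the curve. This is false for fourfolds. The same conclusion holds for adjoint groups with no factor of type $D_n$ or ${}^2A_{2m+1}$, and for any reductive group over these fields the defect is a finite abelian group. Along the way we show that $R$-equivalence is the only obstruction to weak approximation for reductive groups over any field of characteristic zero.
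\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be an algebraic group over a field $K$, and let $S$ be a finite set of inequivalent discrete valuations of $K$, with completions $K_v$. The group $G$ \emph{has weak approximation with respect to $S$} if $G(K)$ is dense in $\prod_{v\in S}G(K_v)$. For the additive group this is the approximation theorem for valuations, and it follows for every group that is rational as a variety. For nonrational groups the answer depends on the field.

Simply connected and adjoint semisimple groups have weak approximation over number fields \cite[\S 7.3]{PR} and over function fields of complex surfaces \cite{CGP,dJHS}. These fields have virtual cohomological dimension two. Kneser \cite{Kne} raised the question for simply connected groups over arbitrary fields, and Platonov \cite{Pla} answered it in the negative. Platonov's conjecture that adjoint groups are rational was disproved by Merkurjev \cite{MerR}. Recently Biswas \cite{Bis} found adjoint groups of type $D_n$ that fail weak approximation at a single valuation, and Becher and Rasson \cite{BR} lowered the transcendence degree in such examples.

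Simply connected groups already fail weak approximation over $\mathbb{C}(x,y,z,t)$. This leaves dimension three, that is, fields such as $\mathbb{C}(x,y,z)$ and $\mathbb{Q}(t)$. Quasi-split groups are covered by work of Th\u{a}\'{n}g \cite{Tha}. For isotropic groups the question reduces to the Kneser--Tits problem over the completions, for which see \cite[Corollaire 8.10]{GilKT} and the references in \cite[\S 1.2]{Ces}. These methods rely on unipotent elements, which anisotropic groups do not have.

The known obstruction comes from $R$-equivalence. Let $RG(K)$ be the set of values $\gamma(1)$, where $\gamma\in G(K(t))$ is regular at $0$ and $1$ and $\gamma(0)=1$. It is a normal subgroup, and we write $G(K)/R$ for the quotient. By \cite[Theorem 8]{Bis}, weak approximation for a reductive group forces the map
\begin{equation}\label{locmap}
G(K)/R\longrightarrow \prod_{v\in S}G(K_v)/R
\end{equation}
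to be surjective. The converse is known for tori \cite{CS}, for isotropic simply connected groups \cite{GilKT}, and, by a recent theorem of Sawant \cite[Theorem 3]{Saw}, for all absolutely almost simple simply connected groups.

In this article we answer Kneser's question in dimension three. Let $K$ be the function field of a threefold over an algebraically closed field of characteristic zero, or of a curve over a number field. We show that \emph{every simply connected semisimple $K$-group has weak approximation} with respect to any finite set of discrete valuations of residue characteristic zero. For a threefold, every discrete valuation is of this kind. We prove the same for adjoint groups with no factor of type $D_n$ ($n\geq4$) or ${}^2A_n$ ($n\geq 3$ odd), so in particular in types $C_n$, $E_6$ and $E_7$. For every reductive $K$-group, the closure of $G(K)$ is normal with finite abelian quotient. See Theorem \ref{main} for the statement, and Example \ref{example} for the failure in dimension four.

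The proof has three steps. We first show that the surjectivity of \eqref{locmap} is sufficient, for every reductive group over every field of characteristic zero (Theorem \ref{criterion}). Next we describe $R$-equivalence over the residue fields (Proposition \ref{residue}). This is classical apart from type $E_6$ over number fields, for which we give a short argument. Finally we pass to the completions (Proposition \ref{local}). The main point is that the reductive quotient of a parahoric subgroup of a simply connected group, although rarely simply connected, has a fundamental group of the form (permutation module)$/\Z$. This is enough to make $R$-equivalence trivial, and the argument treats all types and all ranks at once.

We do not treat valuations of positive residue characteristic, and for the excluded adjoint types we prove only finiteness. Nor do we prove that $G(K)/R=1$ for simply connected $G$. For $\mathbf{SL}_1$ of a central simple algebra, that would be a case of Suslin's conjecture on the vanishing of $\mathrm{SK}_1$ in cohomological dimension three.

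Throughout, all fields have characteristic zero and reductive groups are connected. We write $G^{\sico}$ for the simply connected cover of the derived group of $G$. The algebraic fundamental group $\pi_1(G)$ is the cocharacter lattice of a maximal torus modulo the coroot lattice, viewed as a Galois module. Dynkin diagrams are numbered as in Bourbaki.

\section{A criterion for weak approximation}

In this section we determine the closure of the group of rational points of a reductive group.

\begin{theorem}\label{criterion}
Let $G$ be a reductive group over a field $K$, and let $S$ be a finite set of inequivalent discrete valuations of $K$. Then $RG(K)$ is dense in $\prod_{v\in S}RG(K_v)$, and the closure of $G(K)$ in $\prod_{v\in S}G(K_v)$ is
\[
G(K)\cdot\prod_{v\in S}RG(K_v).
\]
In particular, $G$ has weak approximation with respect to $S$ if and only if \eqref{locmap} is surjective.
\end{theorem}

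We will recover a rational curve in $G$ from its poles by gluing a bundle on $\mathbb{P}^1$. Constructions of this kind occur in the proofs of the norm principle \cite{Gil97,MerN}, and Sawant \cite{Saw} uses one with unipotent transition functions for simply connected groups. To handle all reductive groups, we arrange the poles in pairs that cancel when they collide. We begin with some standard facts.

\begin{lemma}\label{basic}
Let $G$ be a reductive group over a field $K$.
\begin{enumerate}
\item $RG(K)$ is Zariski dense in $G$, and $RG(K_v)$ is open in $G(K_v)$ for every discrete valuation $v$. If $K$ is a number field, the closure of $RG(K)$ in $\prod_{v\text{ real}}G(K_v)$ is open.
\item The group $G(K)/R$ has finite exponent.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $G$ is unirational, there is a smooth morphism $\phi\colon P\to G$ with $P$ nonempty and open in an affine space. After a translation, $1\in\phi(P(K))$. Then $\phi(P(E))\subset RG(E)$ for every field $E\supset K$. Part (1) follows from the implicit function theorem and weak approximation for $P$.

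By (1), every class in $G(K)/R$ contains a regular semisimple element $x$. It lies in a maximal torus $T$. The degree of the splitting field $L$ of $T$ divides $|\GL_r(\Z/3)|$, where $r$ is the rank of $G$. The element $x^{[L:K]}=N_{L/K}(x)$ comes from the rational torus $R_{L/K}(T_L)$, so it lies in $RG(K)$.
\end{proof}

Let $\mu$ be a cocharacter of $G$ over a field $L\supset K$. Let $U^{\pm}$ be the unipotent radicals of the two opposite parabolic subgroups defined by $\mu$. For $d\geq0$, let $V(\mu,d)$ be the affine space over $L$ of tuples $y=(a,b,X_1,X_2,X_3)$. Here $a,b$ are scalars, and $X_1,X_3\in\Lie(U^+)[t]$ and $X_2\in\Lie(U^-)[t]$ have degree at most $d$. Put
\[
g_y(t)=\exp(X_1)\exp(X_2)\exp(X_3)\,\mu\Bigl(\frac{t-a}{t-b}\Bigr).
\]
On $\mathbb{A}^1$, this is regular outside $\{a,b\}$, and it is regular everywhere if $a=b$.

\begin{lemma}\label{poles}
Let $a\neq b$ be elements of $L$, and put $A=L[[t-a]]$ and $A'=L[[t-b]]$. Suppose that $\delta\in G(L(t))$ lies in $G(A)\mu(t-a)G(A)$ and in $G(A')\mu(t-b)^{-1}G(A')$. If $d$ is large, there is a point $y\in V(\mu,d)(L)$ with first coordinates $a,b$ such that $g_y^{-1}\delta$ is regular at $a$ and at $b$.
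\end{lemma}
\begin{proof}
Let $Z$ be the centralizer of $\mu$. Since $A$ is local, we have
\[
G(A)=U^+(A)U^-(A)U^+(A)Z(A)
\]
by \cite[XXVI, 5.2]{SGA3}. Hence $\delta=u_1u_2u_3\,\mu(t-a)\,h$ with $u_1,u_3\in U^+(A)$, $u_2\in U^-(A)$ and $h\in G(A)$. In the same way, $\delta=u_1'u_2'u_3'\,\mu(t-b)^{-1}h'$ over $A'$. Choose polynomials $X_j$ that agree to high order with $\log u_j$ at $a$ and with $\log u_j'$ at $b$. Then
\[
g_y^{-1}\delta=\mu(t-b)\cdot\mu(t-a)^{-1}\,\epsilon\,\mu(t-a)\cdot h,
\]
where $\epsilon\in G(A)$ is congruent to $1$ modulo a high power of $t-a$. This element lies in $G(A)$. The argument at $b$ is the same.
\end{proof}

Now let $E=\prod_iE_i$ be a finite product of finite extensions of $K$, and let $\mu_i$ be a cocharacter of $G$ over $E_i$. The Weil restriction
\[
B=\prod_iR_{E_i/K}\,V(\mu_i,d)
\]
is an affine space over $K$. A geometric point of $B$ is a family $y=(y_\sigma)$ indexed by the $K$-homomorphisms $\sigma\colon E\to\overline K$. We write $a_\sigma,b_\sigma$ for the first two coordinates of $y_\sigma$. We call $y$ \emph{solvable} if:
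\begin{enumerate}
\item[(i)] the sets $\{a_\sigma,b_\sigma\}$ are pairwise disjoint and contain neither $0$ nor $1$;
\item[(ii)] there is a rational map $\delta_y\colon\mathbb{P}^1\dashrightarrow G$, regular outside these sets, such that $\delta_y(0)=1$ and each $g_{y_\sigma}^{-1}\delta_y$ is regular at $a_\sigma$ and $b_\sigma$.
\end{enumerate}
Note that (i) allows $a_\sigma=b_\sigma$. The map $\delta_y$ is unique: if $\delta'$ is another one, then $\delta_y^{-1}\delta'$ is regular on $\mathbb{P}^1$, hence constant.

\begin{lemma}\label{gluing}
The solvable points are the geometric points of an open $K$-subvariety $B^\circ\subset B$, and $e(y)=\delta_y(1)$ defines a $K$-morphism $e\colon B^\circ\to G$. There is a point $y_0\in B^\circ(K)$ with $e(y_0)=1$. Consequently $e(B^\circ(K))\subset RG(K)$.
\end{lemma}
\begin{proof}
The definition is Galois invariant and $\delta_y$ is unique, so we may construct $B^\circ$ and $e$ over $\overline K$. Let $B'\subset B$ be the open set defined by (i), and embed $G$ in $\GL_n$. Let $W_0\subset\mathbb{P}^1\times B'$ be the complement of all the sections $a_\sigma,b_\sigma$. Let $W_\sigma$ be the complement of $\infty$ and of the sections $a_\tau,b_\tau$ with $\tau\neq\sigma$. These open sets cover $\mathbb{P}^1\times B'$, and $W_\sigma\cap W_\tau\subset W_0$ for $\sigma\neq\tau$. The transition functions $g_{y_\sigma}$ on $W_0\cap W_\sigma$ therefore define a vector bundle $\mathcal{E}$ of rank $n$.

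Let $B^\circ$ be the set of $y\in B'$ for which the bundle $\mathcal{E}_y$ on $\mathbb{P}^1$ is trivial. It contains all solvable points. It is open, because it is defined by the vanishing of the cohomology of $\mathcal{E}_y(-1)$. By cohomology and base change, $\mathcal{E}$ is pulled back from the base over $B^\circ$. Its given trivialization along $t=0$ thus extends to $\mathbb{P}^1\times B^\circ$. In other words, over $B^\circ$ there is a morphism $\delta\colon W_0\to\GL_n$, equal to $1$ along $t=0$, such that each $g_{y_\sigma}^{-1}\delta$ extends to a morphism $W_\sigma\to\GL_n$.

The cosets $G\delta$ and $Gg_{y_\sigma}^{-1}\delta$ agree, so they define a morphism $\mathbb{P}^1\times B^\circ\to G\backslash\GL_n$. The target is affine since $G$ is reductive, so this morphism does not depend on $t$. Setting $t=0$, we see that $\delta$ and the $g_{y_\sigma}^{-1}\delta$ take values in $G$. Hence every point of $B^\circ$ is solvable, and $e=\delta|_{t=1}$ is a morphism.

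Choose a generator $a$ of the $K$-algebra $E$ such that $a$ and $1-a$ are units. The point $y_0=(a,a,0,0,0)$ is solvable with $\delta_{y_0}=1$. Any point of $B^\circ(K)$ is joined to $y_0$ by a line, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Let $N$ be the closure of $RG(K)$. Fix $v\in S$ and $g\in RG(K_v)$. We claim that $N$ contains the element with component $g$ at $v$ and $1$ elsewhere.

Write $g=\gamma(1)$ with $\gamma\in G(K_v(t))$ and $\gamma(0)=1$. After an automorphism of $\mathbb{P}^1$ fixing $0$ and $1$, we may assume that $\gamma$ is regular at $\infty$. Its poles are finitely many closed points of $\mathbb{A}^1$, with residue fields $L_i=K_v(\theta_i)$, where $\theta_i$ is the class of $t$. By the Cartan decomposition (see \cite{AHH}), there is a cocharacter $\mu_i$ of $G$ over $L_i$ such that
\[
\gamma\in G(L_i[[t-\theta_i]])\,\mu_i(t-\theta_i)\,G(L_i[[t-\theta_i]]).
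\]
We may replace $\mu_i$ by any $G(L_i)$-conjugate. The scheme of cocharacters of $G$ is smooth, and the $G(L_i)$-orbits on its $L_i$-points are open. By Krasner's lemma, the algebraic closure of $K$ in $L_i$ is a dense henselian subfield, so the points over this subfield are dense. We may therefore assume that $\mu_i$ is defined over a finite extension $E_i$ of $K$ inside $L_i$. Enlarging $E_i$, we may also assume that $E_iK_v=L_i$. With $E=\prod_iE_i$, we get a decomposition $E\otimes_KK_v=\prod_iL_i\times E'$.

Let $s\in K_v^\times$ be such that the conjugates of all the $\theta_i$ and $\theta_i/s$ are pairwise distinct and different from $1$. This excludes finitely many values of $s$. Put
\[
\delta(t)=\gamma(st)^{-1}\gamma(t).
\]
Then $\delta(0)=1$, and the poles of $\delta$ on $\mathbb{P}^1$ are the conjugates just listed. Lemma \ref{poles} applies to $\delta$ over $L_i$, with $\mu=\mu_i$, $a=\theta_i$ and $b=\theta_i/s$. For $d$ large it gives points $y_i\in V(\mu_i,d)(L_i)$.

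Form $B$ from these $E_i$, $\mu_i$ and $d$. Let $y_v\in B(K_v)$ have component $y_i$ on $L_i$ and component $(a',a',0,0,0)$ on $E'$, with $a'\in E'$ general enough for (i) to hold. Then $y_v$ is solvable with $\delta_{y_v}=\delta$, so $e(y_v)=\gamma(s)^{-1}g$. For $w\in S\setminus\{v\}$ put $y_w=y_0$. Weak approximation for $B^\circ$ and Lemma \ref{gluing} show that $N$ contains the element with component $\gamma(s)^{-1}g$ at $v$ and $1$ elsewhere. Letting $s$ tend to $0$ proves the claim.

Thus $RG(K)$ is dense in $\prod_vRG(K_v)$, and the closure of $G(K)$ contains the subgroup $G(K)\cdot\prod_vRG(K_v)$. This subgroup is open by Lemma \ref{basic}, hence closed, and the theorem follows.
\end{proof}

\section{$R$-equivalence over the residue fields}

We call a field \emph{admissible} if it is a number field, the function field of a surface over an algebraically closed field, or a field of cohomological dimension at most one. Finite extensions of admissible fields are admissible. The goal of this section is the following result, which will be applied in \S 3 to reductions of parahoric group schemes.

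\begin{proposition}\label{residue}
Let $H$ be a reductive group over an admissible field $\kappa$. Then $H(\kappa)/R$ is a finite abelian group. It is trivial in each of the following cases:
\begin{enumerate}
\item there is an exact sequence $0\to\Z\to P\to\pi_1(H)\to0$ of Galois modules, with $P$ a permutation module;
\item the Galois group acts on $\pi_1(H)$ through a finite group whose Sylow subgroups are cyclic.
\end{enumerate}
\end{proposition}

We first recall what is known. Choose an exact sequence
\[
0\to Q_*\to P\to\pi_1(H)\to0,
\]
where $P$ is a permutation module and $H^1(\Gamma',Q_*)=0$ for every open subgroup $\Gamma'$ of the Galois group. Let $Q$ be the torus with cocharacter lattice $Q_*$. It is the flasque torus of $H$, and it is unique up to quasi-trivial factors \cite[\S\S 3, 6]{CT}. The group $H^1(\kappa,Q)$ is finite \cite{CS,CGP}. It vanishes in case (1), where we may take $Q=\Gm$. It also vanishes in case (2), where $Q$ is a direct factor of a quasi-trivial torus by the theorem of Endo and Miyata (see \cite[\S 1]{CS}).

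If $\kappa$ is not a number field, then $H(\kappa)/R\simeq H^1(\kappa,Q)$ by \cite[Th\'eor\`eme 8.4]{CT}. That theorem requires cohomological dimension at most two, equality of period and index over finite extensions, and the vanishing of $H^1$ for simply connected groups. For surfaces, the last two conditions hold by \cite{dJ,dJHS}. If $\kappa$ is a number field, there is an exact sequence
\begin{equation}\label{nfseq}
H^{\sico}(\kappa)/R\longrightarrow H(\kappa)/R\longrightarrow H^1(\kappa,Q)\longrightarrow1
\end{equation}
by \cite{Gil97} and \cite[Th\'eor\`eme 9.3]{CT}. Its first term is trivial when $H$ has no factor of type $E_6$ (see \cite[\S 9]{CT}). The trialitarian case of this is due to Chernousov and Timoshenko \cite{ChT}.

So it remains to treat simply connected groups of type $E_6$ over number fields. This case also follows from the Margulis--Platonov conjecture, a proof of which has been announced in \cite{OAI}. We give a direct argument by reduction to type $D_4$. A reduction to that type was used for isotropic groups in \cite[\S 8]{GilKT}.

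\begin{lemma}\label{d4}
Let $G$ be a simply connected group of type $E_6$ over a field $k$. Let $z\in G(k)$ be an element that is geometrically of the form $\alpha^\vee(-1)$ for a root $\alpha$, and let $H$ be its centralizer, which is semisimple of type $A_1\times A_5$. There is a dense open subvariety $\Omega\subset G$ with the following property. For $x\in\Omega(k)$, put $z'=xzx^{-1}$ and $s=z'z$. Then $z$ and $z'$ lie in a simply connected $k$-subgroup $M$ of type $D_4$ such that:
\begin{enumerate}
\item $z$ and $z'$ are conjugate in $M(\overline k)$;
\item $C=M\cap H$ is semisimple, and $\pi_1(C)\to\pi_1(H)$ is an isomorphism of groups of order $2$;
\item $\Lie(M)$ contains all $X\in\Lie(G)$ with $\Ad(s)X=X$ and $\Ad(z)X=-X$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first work over $\overline k$. All roots are conjugate, so $\alpha$ is a root of a Levi subgroup with derived group $M_0\simeq\mathbf{Spin}_8$. Let $Z$ be the connected center of this Levi subgroup; it has dimension $2$. The centralizers $H$ and $M_0\cap H$ are connected by Steinberg's theorem. Their roots are the roots $\beta$ of $G$, respectively $M_0$, with $\langle\beta,\alpha^\vee\rangle$ even, so their types are $A_1\times A_5$ and $A_1^4$. Both fundamental groups have order $2$, and pairing with $\alpha$ identifies each of them with $\Z/2$.

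The image of $z$ in $\mathbf{SO}_8$ has two eigenspaces of dimension $4$. Hence $z$ acts by inversion on some maximal torus $T$ of $M_0$. No root of $E_6$ is orthogonal to a subsystem $D_4$, so no root of $G$ with respect to $TZ$ is trivial on $T$. For $m$ in a dense open subset $T^\circ\subset T$, the connected centralizer of $mzm^{-1}z=m^2$ is therefore $TZ$.

Let $\mathfrak{h}=\Lie(H)$ and $m\in T^\circ$. The space $\mathfrak{h}\cap\Ad(m)\mathfrak{h}$ is fixed by $z$ and by $m^2$, so it equals $\Lie(Z)$. Thus $\mathfrak{h}+\Ad(m)\mathfrak{h}$ has dimension $38+38-2=74$. For the Killing form, this sum is orthogonal to the nondegenerate subspace $\Lie(T)$, which has dimension $4$. It follows that $\mathfrak{h}+\Lie(T)+\Ad(m)\mathfrak{h}=\Lie(G)$. So the product map $H\times T^\circ\times H\to G$ is dominant. Let $\Omega$ be a dense open $k$-subvariety contained in its image.

Let $x\in\Omega(k)$, and write $x=hmh'$ over $\overline k$. Then $z'=hmzm^{-1}h^{-1}$ and $s=hm^2h^{-1}$. Put $M=hM_0h^{-1}$. The torus $hZh^{-1}$ is the connected centralizer of $\{z,s\}$, and $M$ is the derived group of the centralizer of this torus. Hence $M$ is defined over $k$. Properties (1) and (2) follow by conjugation by $h$. The elements $X$ in (3) form the space $\Ad(h)\Lie(T)$.
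\end{proof}

\begin{lemma}\label{e6}
If $G$ is simply connected of type $E_6$ over a number field $k$, then $G(k)/R=1$.
\end{lemma}
\begin{proof}
We first find an element $z$ as in Lemma \ref{d4}. Let $Y$ be the variety of maximal parabolic subgroups attached to the vertex $2$, whose fundamental weight is the highest root. This vertex is distinguished in every Tits index of type $E_6$ over a nonarchimedean local field \cite{Tit66}. Let $L$ be a totally imaginary quadratic extension of $k$. By Harder's Hasse principle for projective homogeneous varieties \cite[Satz 4.3.3]{Har}, the variety $Y_L$ has a point, and so it is rational. The type of $Y$ is self-opposite, so we can choose $P\in Y(L)$ opposite to its conjugate $\overline P$. The Levi subgroup $P\cap\overline P$ descends to $k$. Its connected center is geometrically the image of a coroot, and we let $z$ be its element of order $2$.

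Let $x\in G(k)$. The groups $G(k_v)$ with $v$ real are connected, since $G$ is simply connected. By Lemma \ref{basic}, $RG(k)$ is dense in their product and Zariski dense in $G$. Without changing the class of $x$, we may thus assume that $x\in\Omega(k)$ and that $x$ is close to $1$ at every real place. Let $z',s,M,C$ be as in Lemma \ref{d4}, and let $\xi\in H^1(k,C)$ be the class of the torsor
\[
\{c\in M: czc^{-1}=z'\}.
\]

At a real place we have $s=\exp X$ with $X$ small. Since $zsz=s^{-1}$, the element $X$ satisfies the conditions in Lemma \ref{d4}(3). Then $r=\exp(X/2)$ lies in $M(\mathbb{R})$, and $rzr^{-1}=r^2z=z'$. So $\xi$ is trivial at the real places.

The image of $\xi$ in $H^1(k,H)$ is trivial, because $z'=xzx^{-1}$. By Lemma \ref{d4}(2), the image of $\xi$ in $H^2(k,\mu_2)$ is trivial as well, so $\xi$ lifts to a class $\tilde\xi\in H^1(k,C^{\sico})$. At each real place, $\tilde\xi$ comes from $H^1(\mathbb{R},\mu_2)$. Acting by an element of $H^1(k,\mu_2)$ with suitable signs, we make $\tilde\xi$ trivial at all real places. The Hasse principle for $C^{\sico}$ \cite[Theorem 6.6]{PR} now shows that $\xi$ is trivial.

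Hence $x\in M(k)H(k)$. We have $M(k)/R=1$ since $M$ is simply connected of type $D_4$. We also have $H(k)/R=1$ by \eqref{nfseq}, since $H$ has type $A_1\times A_5$ and $\pi_1(H)=\Z/2$. Therefore $x\in RG(k)$.
\end{proof}

Together with the results recalled above, Lemma \ref{e6} proves Proposition \ref{residue}.

\section{$R$-equivalence over the completions}

An adjoint group over a field $F$ is a product of groups $R_{F_i/F}(G_i)$ with $G_i$ absolutely simple, and we refer to the $G_i$ as its \emph{factors}. In this section we prove the following.

\begin{proposition}\label{local}
Let $F$ be a complete discretely valued field with admissible residue field $\kappa$, and let $G$ be a reductive $F$-group.
\begin{enumerate}
\item If $G$ is semisimple and simply connected, then $G(F)/R=1$.
\item If $G$ is adjoint and has no factor of type $D_n$ with $n\geq4$ or of type ${}^2A_n$ with $n\geq3$ odd, then $G(F)/R=1$.
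\item In general, $G(F)/R$ is a finite abelian group.
\end{enumerate}
\end{proposition}

Let $v$ be the valuation and $\cO\simeq\kappa[[\pi]]$ the valuation ring of $F$. Let $F^{\nr}$ be the maximal unramified extension, $I$ its absolute Galois group, and $\Gamma=\operatorname{Gal}(F^{\nr}/F)$. The group $G$ is quasi-split over $F^{\nr}$ by Steinberg's theorem. We use the following facts from Bruhat--Tits theory; see \cite[\S\S 4.6, 5.2]{BT}, \cite[\S 3.5]{Tit79} and \cite{HR}.

\begin{enumerate}
\item[(a)] Each $\Gamma$-stable facet $\mathbf{f}$ of the building of $G$ over $F^{\nr}$ defines a parahoric group scheme $\cP$. It is smooth and affine over $\cO$, has connected fibers, and has generic fiber $G$. We write $H_\cP$ for the maximal reductive quotient of its special fiber.
\item[(b)] If $G$ is semisimple and simply connected, then $G(F)$ is generated by the subgroups $\cP(\cO)$.
\item[(c)] There is a Kottwitz homomorphism $\omega\colon G(F)\to(\pi_1(G)_I)^\Gamma$, functorial in $G$ and equal to $v$ for $\Gm$. The stabilizer of $\mathbf{f}$ in $\ker\omega$ is $\cP(\cO)$, and $G^{\sico}(F)$ acts transitively on the maximal $\Gamma$-stable facets. Hence, for one such facet, $\ker\omega$ is the product of the image of $G^{\sico}(F)$ with $\cP(\cO)$.
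\end{enumerate}

\begin{lemma}\label{levi}
The image of $\cP(\cO)$ in $G(F)/R$ is a quotient of $H_\cP(\kappa)/R$.
\end{lemma}
\begin{proof}
Write $H=H_\cP$, and let $\cP_n$ be the Weil restriction of $\cP\otimes\cO/\pi^n$ to $\kappa$. The surjection $\cP_n\to H$ has a unipotent kernel $N_n$. By Mostow's theorem on Levi subgroups, we can choose compatible homomorphic sections $H\to\cP_n$, one $n$ at a time. Then $\cP(\cO)=N\rtimes H(\kappa)$, where $N=\varprojlim N_n(\kappa)$. The group $N$ is uniquely divisible, so it has trivial image in $G(F)/R$ by Lemma \ref{basic}(2).

It remains to see that $H(\kappa)\to G(F)$ is induced by a homomorphism of algebraic groups $H_F\to G$. Choose a closed embedding $\cP\subset\GL_{m,\cO}$. The sections give compatible representations $\rho_n$ of $H$ on $(\cO/\pi^n)^m$. Since $H$ is linearly reductive, the identity of $\kappa^m$ lifts to compatible $H$-equivariant $\kappa$-linear maps $\kappa^m\to(\cO/\pi^n)^m$. These define $c\in\GL_m(\cO)$ such that $\rho_n\equiv c\rho_1c^{-1}$ modulo $\pi^n$ for all $n$. The homomorphism $c\rho_1c^{-1}\colon H_\cO\to\GL_{m,\cO}$ factors through $\cP$ modulo every power of $\pi$, so it factors through $\cP$. Its generic fiber is the required homomorphism.
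\end{proof}

\begin{lemma}\label{pi1}
Suppose that $G$ is absolutely almost simple, and let $\Delta$ be its local Dynkin diagram over $F^{\nr}$. Then $\Gamma$ acts on $\pi_1(H_\cP)$ through its image in $\operatorname{Aut}(\Delta)$. If $G$ is simply connected, there is a $\Gamma$-stable subset $J\subsetneq\Delta$ and an exact sequence of $\Gamma$-modules
\[
0\longrightarrow\Z\longrightarrow\Z[\Delta\setminus J]\longrightarrow\pi_1(H_\cP)\longrightarrow0.
\]
\end{lemma}
\begin{proof}
Over $F^{\nr}$, choose a maximal split torus $T$ whose apartment contains $\mathbf{f}$, and an alcove of this apartment whose closure contains $\mathbf{f}$. Let $Y$ be the cocharacter lattice of $T$. The simple affine roots are indexed by $\Delta$. Let $a_i$ be their gradients and $a_i^\vee\in Y$ the corresponding coroots, and let $J\subsetneq\Delta$ index the simple affine roots that vanish on $\mathbf{f}$. By \cite[3.5.1, 3.5.2]{Tit79}, over $\overline\kappa$ the group $H_\cP$ has a maximal torus with cocharacter lattice $Y$ and simple coroots $a_j^\vee$, $j\in J$. Thus
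\[
\pi_1(H_\cP)=Y/\langle a_j^\vee:j\in J\rangle.
\]

The parahoric subgroup of $G(F^{\nr})$ attached to $\mathbf{f}$ acts transitively on the choices of torus and alcove, and it acts trivially on $\pi_1(H_\cP)$. So each $\gamma\in\Gamma$ can be composed with an element of this subgroup so as to preserve our choices. The resulting automorphism of $Y$ sends $a_i^\vee$ to $a_{\gamma i}^\vee$ and induces the action of $\gamma$ on $\pi_1(H_\cP)$. The $a_i^\vee$ span $Y\otimes\mathbb{Q}$, so the first assertion follows.

Every relative root is the gradient of an affine root, and over $F^{\nr}$ every affine root is conjugate to a simple one under the affine Weyl group. Hence the $a_i^\vee$ generate the relative coroot lattice. If $G$ is simply connected, this lattice is $Y$. Indeed, $Y$ then has a basis consisting of the sums over the $I$-orbits of absolute simple coroots, and each such sum is a relative coroot.

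We obtain a surjection $\Z[\Delta]\to Y$. Since the alcove is a simplex, its kernel is generated by one element, all of whose coefficients are positive. This generator is fixed by $\Gamma$, and it has nonzero image in $\Z[\Delta\setminus J]$. Dividing by $\Z[J]$ gives the exact sequence.
\end{proof}

For adjoint groups we must also deal with the image of $\omega$.

\begin{lemma}\label{kottwitz}
Let $G$ be adjoint of type $C_n$ with $n$ even, of inner type $E_6$, or of type $E_7$. Then $\omega(RG(F))=\omega(G(F))$.
\end{lemma}
\begin{proof}
The center of $G^{\sico}$ is $\mu_p$, with $p=3$ for $E_6$ and $p=2$ otherwise. Let $G'=(G^{\sico}\times\Gm)/\mu_p$, and let $\nu\colon G'\to\Gm$ be the character $(x,c)\mapsto c^p$, whose kernel is $G^{\sico}$. By Hilbert's Theorem 90, the map $G'(F)\to G(F)$ is surjective. Its composition with $\omega$ is $v\circ\nu$ modulo $p$.

We may assume that $\omega(G(F))\neq0$. Then $\nu(G'(F))$ contains a uniformizer $\lambda$. Put $\pi=-\lambda$, identify $F$ with $\kappa((\pi))$, and let $F_\infty$ be the union of the fields $F_m=\kappa((\pi^{1/m}))$. Every torsor over $F_\infty$ under a linear algebraic $\kappa$-group comes from $\kappa$ \cite[Proposition 5.4]{Flo}. Applying this to the automorphism group of the split form, we find an adjoint $\kappa$-group $G_0$ of inner type that becomes isomorphic to $G$ over $F_\infty$.

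We claim that $G_0$ has a cocharacter with nonzero class in $\pi_1(G_0)$ over an extension $\kappa'/\kappa$ of degree prime to $p$.

Suppose first that the type is $C_n$, so that $G_0=\mathbf{PGSp}(A,\sigma)$ and $\nu$ is the multiplier. It suffices to show that $\sigma$ is hyperbolic, which is clear if $A$ is split. Otherwise $A$ has index $2$, since $\kappa$ is admissible. Then $\sigma$ is adjoint to a hermitian form of rank $n$ over a quaternion algebra. Its trace form $q$ is the product of the quaternion norm form with a form of even dimension $n$, so $q\in I^3\kappa$. Over $F_\infty$ we have $\lambda q\simeq q$. Every ordering of $\kappa$ extends to $F_\infty$, where $-\lambda$ is a square, so all signatures of $q$ vanish. Since $I^3\kappa$ is torsion free, $q$ is hyperbolic. By Jacobson's theorem, so is $\sigma$.

Suppose next that the type is $E_6$ or $E_7$, and let $t_G\in H^2(F,\mu_p)$ be the Tits class. The class $(\lambda)\in H^1(F,\mu_p)$ has trivial image in $H^1(F,G^{\sico})$. The Rost invariant of this image is $\pm\,t_G\cup(\lambda)$ by \cite{GQ}, so $t_G\cup(\lambda)=0$. Write $t_G=\beta+\chi\cup(\pi)$ with $\beta\in H^2(\kappa,\mu_p)$ and $\chi\in H^1(\kappa,\Z/p)$. Since $(\pi)\cup(-\pi)=0$, we get $\beta\cup(\lambda)=0$, and taking the residue gives $\beta=0$. Thus $t_G$ vanishes over $F_\infty$. It follows that $G_0$ has trivial Tits class, so it is a twist of the split group by a torsor under the split simply connected group.

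Such a torsor is trivial over $\kappa(\sqrt{-1})$. This proves the claim for $E_6$. It is trivial over $\kappa$ itself unless $\kappa$ is a number field with a real place. In that case, for type $E_7$, the group $G_0$ is split at the finite places, and at the real places it is split or has index $E_{7,3}^{28}$. The vertex $7$ is distinguished at every place, hence over $\kappa$ by \cite[Satz 4.3.3]{Har}. The corresponding fundamental coweight is then a $\kappa$-cocharacter with nonzero class. The claim is proved.

For some $m$, we thus obtain a cocharacter of $G$ with nonzero class over $L=\kappa'F_m$. It lifts to a cocharacter $\mu$ of $G'_L$, and $l=\langle\nu,\mu\rangle$ is prime to $p$. The element $\mu(\pi^{1/m})$ lies in $RG'(L)$. The norm principle of Gille and Merkurjev \cite{Gil97,MerN} states that
\[
N_{L/F}\bigl(\nu(RG'(L))\bigr)\subset\nu(RG'(F)).
\]
So $\nu(RG'(F))$ contains an element of valuation $l\,[\kappa':\kappa]$, which is prime to $p$. Hence $\omega(RG(F))=\Z/p$.
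\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
The formation of $G(F)/R$ commutes with products and Weil restrictions, so in (1) and (2) we may assume that $G$ is absolutely almost simple.

(1) By Lemma \ref{pi1} and Proposition \ref{residue}(1), we have $H_\cP(\kappa)/R=1$ for every parahoric group scheme $\cP$. By Lemma \ref{levi}, every $\cP(\cO)$ lies in $RG(F)$. These subgroups generate $G(F)$ by (b).

(2) Adjoint groups of types ${}^1A_n$, ${}^2A_n$ with $n$ even, $B_n$, and $C_n$ with $n$ odd have trivial $R$-equivalence over every field \cite[\S 2]{MerR}. Types $G_2$, $F_4$ and $E_8$ are covered by (1). The remaining types are $C_n$ with $n$ even, $E_6$ and $E_7$. For these, $\operatorname{Aut}(\Delta)$ is trivial, $\Z/2$ or $S_3$, so all its subgroups have cyclic Sylow subgroups. By Lemma \ref{pi1} and Proposition \ref{residue}(2), we have $H_\cP(\kappa)/R=1$. Now (c), part (1) and Lemma \ref{levi} give $\ker\omega\subset RG(F)$. In outer type $E_6$ the target of $\omega$ is zero. In the other cases we conclude by Lemma \ref{kottwitz}.

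(3) The commutator morphism $G\times G\to G$ factors through $G^{\sico}$, so $G(F)/R$ is abelian by (1). The image of $\ker\omega$ in it is finite by (c), part (1), Lemma \ref{levi} and Proposition \ref{residue}. The image of $\omega$ is finitely generated. So $G(F)/R$ is a finitely generated abelian group, and it is finite by Lemma \ref{basic}(2).
\end{proof}

\section{Weak approximation in dimension three}

We can now combine the criterion of \S 1 with the local computation of \S 3.

\begin{theorem}\label{main}
Let $K$ be the function field of a threefold over an algebraically closed field of characteristic zero, or of a curve over a number field. Let $S$ be a finite set of inequivalent discrete valuations of $K$ with residue fields of characteristic zero, and let $G$ be a reductive $K$-group.
\begin{enumerate}
\item If $G$ is semisimple and simply connected, then $G$ has weak approximation with respect to $S$.
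\item The same holds if $G$ is adjoint and has no factor of type $D_n$ with $n\geq4$ or of type ${}^2A_n$ with $n\geq3$ odd.
\item In general, the closure of $G(K)$ is an open normal subgroup of $\prod_{v\in S}G(K_v)$. The quotient is the cokernel of \eqref{locmap}, and it is a finite abelian group.
\end{enumerate}
\end{theorem}
\begin{proof}
We check that the residue field of each $v\in S$ is admissible. In the case of a curve, $v$ is trivial on the field of constants, so its residue field is a number field. In the case of a threefold, every discrete valuation is trivial on the constants, whose multiplicative group is divisible. By Abhyankar's inequality, the residue field has transcendence degree at most $2$, and it is finitely generated if equality holds. Otherwise it has cohomological dimension at most one, by Tsen's theorem.

The hypotheses in (1) and (2) are preserved by the base change from $K$ to $K_v$. By Proposition \ref{local}, the group $\prod_{v\in S}G(K_v)/R$ is finite abelian, and it is trivial in cases (1) and (2). All three assertions now follow from Theorem \ref{criterion}.
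\end{proof}

We end with a version of Platonov's counterexample \cite{Pla}, which shows that the dimension in part (1) cannot be raised.

\begin{example}\label{example}
Let $k=\mathbb{C}(x,y,z)$ and $K=k(t)$. Let $A$ be the biquaternion algebra $(x,y)\otimes(z,t)$ over $K$, and let $G=\mathbf{SL}_1(A)$. For every field $E\supset K$ we have $G(E)/R=\mathrm{SK}_1(A_E)$ \cite[\S 18.2]{Vos}. By a theorem of Rost, there is an injective homomorphism
\[
r\colon\mathrm{SK}_1(A_E)\longrightarrow H^4(E,\Z/2),
\]
functorial in $E$, which sends the scalar $\sqrt{-1}$ to $(x)\cup(y)\cup(z)\cup(t)$; see \cite[\S 17]{KMRT}.

Let $g\in G(K)$. At a closed point $w\neq0,\infty$ of $\mathbb{P}^1_k$, the group $G$ has good reduction, so $G(K_w)/R\simeq G(k(w))/R$ \cite[Theorem 2.4]{Ces}. This group is trivial by Rost's theorem over $k(w)$, a field of cohomological dimension three. Hence $r(g)$ has no residue at $w$. By the reciprocity law on $\mathbb{P}^1_k$, its residues at $0$ and $\infty$ are equal.

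The residue of $r(\sqrt{-1})$ at $0$ is $(x)\cup(y)\cup(z)\neq0$. So the class of the element $(\sqrt{-1},1)\in G(K_0)\times G(K_\infty)$ is not in the image of \eqref{locmap}. Thus $G$ fails weak approximation with respect to $\{0,\infty\}$.
\end{example}

\end{document}
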